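\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\nck}{\operatorname{NC}^{(k)}}
\newcommand{\park}{\operatorname{Park}^{(k)}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Chain enumeration of invariant noncrossing partitions]
{Chain enumeration of rotation-invariant $k$-divisible noncrossing partitions
of all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

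\begin{abstract}
We give a product formula for the number of multichains of $k$-divisible
noncrossing partitions which are invariant under a rotation and have a
prescribed type. It holds for every irreducible well-generated complex
reflection group and every rotation, and it extends the rank- and type-selected
formulas of Krattenthaler, M\"uller and Kim. The proof identifies noncrossing
parking functions with the fixed points of an explicit polynomial map, which
establishes the intermediate parking conjecture of Armstrong, Reiner and
Rhoades and its Fuss analogue. We also prove the cyclic sieving conjecture of
Reiner and Sommers.
\end{abstract}

\maketitle

\section{Introduction}

Let $W\subset GL(V)$ be an irreducible well-generated complex reflection group
of rank $n$, for instance an irreducible finite Coxeter group. Its degrees are
$d_1\le\cdots\le d_n$, and $h=d_n$ is its \emph{Coxeter number}. A \emph{flat}
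is an intersection of reflecting hyperplanes. Fix a \emph{Coxeter element} $c$,
that is, an element with an $e^{2\pi\ii/h}$-eigenvector outside the
hyperplanes. Let $\len(w)$ be the least number of reflections with product $w$,
and write $u\le w$ if $\len(u)+\len(u^{-1}w)=\len(w)$. A factorization of $c$ is
\emph{reduced} if the lengths of its factors add up to $n$.

Armstrong's poset $\nck(W)$ of \emph{$k$-divisible noncrossing partitions}
\cite{Arm} consists of the reduced factorizations $\pi=(w_0;w_1,\dots,w_k)$ of
$c$, where $\pi\le\pi'$ if $w_j'\le w_j$ for $1\le j\le k$. The \emph{flat of
$\pi$} is the fixed space $X(\pi)=V^{w_0}$. The \emph{rotation}
\begin{equation}\label{eq:rho}
\rho\pi=(uw_0u^{-1};u,w_1,\dots,w_{k-1}),\qquad u=cw_kc^{-1},
\end{equation}
generates an action of $\Z_{kh}$. For $d\mid kh$ let $\nck(W)_d$ be the subposet
fixed by $\rho^{kh/d}$. When $W=S_n$, these are the noncrossing partitions of a
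$kn$-gon which have block sizes divisible by $k$ and $d$-fold rotational
symmetry. The block sizes are recorded by the orbit of $X(\pi)$.

Multichains $\pi_1\le\cdots\le\pi_\ell$ with given rank jumps
$(s_1,\dots,s_{\ell+1})$ were counted in the classical types by Edelman
\cite{Ede}, Reiner \cite{Rei}, Athanasiadis and Reiner \cite{AR}, and Armstrong
\cite{Arm}. Krattenthaler and M\"uller \cite{KM1} prescribed the block sizes of
$\pi_1$ as well, and Kim \cite[Theorems 1.1--1.3]{Kim} proved their formulas in
types $A$, $B$ and $D$ combinatorially. Kim also treated one case with $d>1$,
namely $\operatorname{NC}^{(2k)}(S_{2n+1})_2$. If $\pi_1$ is to have $b_i$ pairs
of noncentral blocks of size $2ki$, and $b=\sum b_i$, he found
\begin{equation}\label{eq:kim}
\binom{b}{b_1,\dots,b_n}\binom{2kn+k}{s_2}\cdots\binom{2kn+k}{s_{\ell+1}}
\end{equation}
multichains. This proved Armstrong's conjecture that the zeta polynomial of this
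poset is $\binom{n+\ell(2kn+k)}{n}$.

Since then, the size of $\nck(W)_d$ has been found for all $W$ and $d$ by a
case-by-case cyclic sieving theorem; see \cite{KM2}. Its elements have been
counted by type in the classical types \cite{Rho1,RS}, and for all real groups
when $d=1$ \cite{DJV}. Related counts for positive partitions are in \cite{KS}.
In this paper we allow every $W$ and every $d$, and we prescribe the types of
all elements of the multichain.

Let $\zeta=e^{2\pi\ii/d}$, and let $E$ have maximal dimension among the
$\zeta$-eigenspaces of elements of $W$. By Lehrer and Springer \cite{LS}, the
stabilizer of $E$ induces on $E$ a reflection group $W(d)$. Its degrees are the
$d_i$ divisible by $d$, and its flats are the intersections of $E$ with the
flats of $W$. In Definition~\ref{def:type} we attach to a multichain
$\pi_1\le\cdots\le\pi_\ell$ in $\nck(W)_d$ its \emph{type}, which is a
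$W(d)$-orbit of flags $Y_1\supseteq\cdots\supseteq Y_\ell$ of flats of $W(d)$.
The smallest flat of $W$ containing $Y_i$ is conjugate to $X(\pi_i)$. For $d=1$
the type is just the orbit of $(X(\pi_1),\dots,X(\pi_\ell))$.

For a subspace $Y\subseteq V$, let $W_Y$ be its pointwise stabilizer in $W$. Let
$V_\eta(Y)\subseteq V$ be the sum of the reflection representations of those
irreducible components of $W_Y$ whose Coxeter number is $\eta$. For flats
$Y\supseteq Y'$ of $W(d)$, consider the hyperplanes of $W$ which contain $Y'$
but not $Y\cap V_\eta(Y')$. They cut out an arrangement in $Y\cap V_\eta(Y')$,
whose characteristic polynomial we denote by $\chi_\eta(Y,Y';t)$. Put
\[
K(Y,Y')=\prod_\eta\chi_\eta(Y,Y';k\eta+1).
\]
In particular $K(Y,0)=\chi(Y;kh+1)$, where $\chi(Y;t)$ is the characteristic
polynomial of the restriction to $Y$ of the arrangement of $W(d)$. Finally, let
$N(Y_1,\dots,Y_\ell)$ be the stabilizer of a flag in $W(d)$, and $C(Y)$ the
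pointwise stabilizer of $Y$ in $W(d)$.

\begin{thm}\label{thm:main}
Let $d\mid kh$, and let $Y_1\supseteq\cdots\supseteq Y_\ell$ be flats of $W(d)$.
Put $Y_{\ell+1}=0$. The number of multichains $\pi_1\le\cdots\le\pi_\ell$ in
$\nck(W)_d$ of type $(Y_1,\dots,Y_\ell)$ is
\[
\frac{1}{[N(Y_1,\dots,Y_\ell):C(Y_1)]}\prod_{i=1}^{\ell}K(Y_i,Y_{i+1}).
\]
The number of those for which only the type $Y$ of $\pi_1$ is prescribed is
$\chi(Y;\ell kh+1)/[N(Y):C(Y)]$.
\end{thm}

Each $\chi_\eta$ belongs to a restriction of a reflection arrangement, so it has
integer roots \cite{OS}. The first formula is therefore a product of $\dim Y_1$
factors linear in $k$.

The \emph{rank jump vector} $(s_1,\dots,s_{\ell+1})$ of such a multichain is
given by $s_i=\dim Y_{i-1}-\dim Y_i$, where $Y_0=E$. This agrees with the usual
notion for $d=1$, and with Kim's in \eqref{eq:kim}. Theorem~\ref{thm:main}
expresses every rank-selected count as a sum over flags. We evaluate the sum in
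closed form in the following situation. A flat $Y$ of $W(d)$ \emph{has step
$a>0$} if $\chi(Z;t)=\prod_{0\le i<\dim Z}(t-1-ia)$ for every flat
$Z\subseteq Y$.

\begin{thm}\label{thm:rank}
Let $Y$ have step $a$ and dimension $r=s_2+\cdots+s_{\ell+1}$, and let
$s_1=\dim E-r$. The number of multichains in $\nck(W)_d$ with rank jump vector
$(s_1,\dots,s_{\ell+1})$ and with $\pi_1$ of type $Y$ is
\[
\frac{a^r\,r!}{[N(Y):C(Y)]}\binom{kh/a}{s_2}\cdots\binom{kh/a}{s_{\ell+1}}.
\]
\end{thm}

This contains \eqref{eq:kim} and the formulas of types $A$ and $B$. Together
with Theorem~\ref{thm:D}, which extends the type $D$ formula to $G(m,m,n)$, it
gives closed formulas for all infinite families and all rotations.

Our method rests on parking functions. Armstrong, Reiner and Rhoades \cite{ARR}
for $k=1$, and Rhoades \cite{Rho1} in general, defined a
$W\times\Z_{kh}$-set $\park(W)$ whose $W$-orbits are the elements of $\nck(W)$.
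Call a polynomial map $\Theta:V\to V$ \emph{admissible} if it is
$W$-equivariant, homogeneous of degree $kh+1$, and zero only at the origin. Let
the generator of $\Z_{kh}$ act on $V$ by the scalar $e^{-2\pi\ii/kh}$. The
intermediate parking conjecture asserts that, for some admissible $\Theta$, the
fixed points of $\Theta$ form a copy of $\park(W)$. Among real groups it is
known for the infinite families \cite{ARR,Rho1,Rho2}. Stack \cite{Sta} compared
the two sides case by case for well-generated groups other than $G_{34}$, $E_7$
and $E_8$. For $E_7$ and $E_8$, even the equality of the
$W\times\Z_{kh}$-characters appears to have been open.

\begin{thm}\label{thm:park}
Let $U:V\to\operatorname{End}(V)$ be the polynomial map \eqref{eq:U}. Then
$\Theta(v)=-U(v)^kv$ is admissible, its $(kh+1)^n$ fixed points are simple, and
they form a $W\times\Z_{kh}$-set isomorphic to $\park(W)$. The same isomorphism
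holds for every admissible map whose fixed points are simple.
\end{thm}

The last hypothesis cannot be removed; see Remark~\ref{rem:strong}.

For Weyl groups, Reiner and Sommers \cite{RS} defined $q$-Kreweras numbers
$\operatorname{Krew}(X;q)$ with parameter $kh+1$. They conjectured the following
statement and proved it in the classical types.

\begin{thm}\label{thm:RS}
Let $W$ be an irreducible Weyl group, $X$ a flat, and $d\mid kh$. Then
$\operatorname{Krew}(X;e^{2\pi\ii/d})$ is the number of $\pi\in\nck(W)_d$ for
which $X(\pi)$ is conjugate to $X$.
\end{thm}

The main outside input is Bessis's description of the fibres of the
Lyashko--Looijenga map \cite{Bes}. Its proof is case-free for real groups (see
\cite{Dou1}), and our proofs of the four theorems add no case analysis. The idea
of attacking the parking conjecture and the Kreweras numbers through this map is
due to Gordon and Ripoll and to Douvropoulos; see \cite{Dou2,Dou1}. The operator
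$U$ comes from multiplication by the Euler field in Saito's flat structure
\cite{Sai,KMS}, and the description of powers of that field in canonical
coordinates is familiar from Frobenius manifolds \cite{HM}. We prove what we
need of this directly.

Section~\ref{sec:prelim} recalls parking functions and Bessis's theorem. In
Section~\ref{sec:fields} we compute the multiplicities of the zeros of certain
vector fields. In Section~\ref{sec:park} we interpret these zeros as parking
functions and prove Theorem~\ref{thm:park}. Theorems~\ref{thm:main},
\ref{thm:rank} and \ref{thm:RS} are proved in Sections~\ref{sec:chains},
\ref{sec:rank} and \ref{sec:RS} respectively.

\section{Noncrossing partitions and the discriminant}\label{sec:prelim}

For $v\in V$ let $X(v)$ be the smallest flat containing $v$. By Steinberg's
theorem the stabilizer of $v$ is a reflection group with fixed space $X(v)$. Its
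irreducible components are well-generated \cite[\S2]{Bes}.

\subsection{Noncrossing parking functions}

Let $\pi\le\pi'$ in $\nck(W)$, and write $w_j=u_jw_j'$ for $j\ge1$. Then
\begin{equation}\label{eq:pair}
c=w_0\,(u_1w_1')\cdots(u_kw_k')
\end{equation}
is reduced, and every reduced factorization into $2k+1$ factors arises from
exactly one pair $\pi\le\pi'$. Moving the $u_j$ to the left by conjugation shows
that $w_0\le w_0'$. Since $\len(w)=\codim V^w$ for $w\le c$, it follows that
$X(\pi)\supseteq X(\pi')$.

A \emph{noncrossing parking function} $p=[w,\pi]$ consists of an element
$\pi\in\nck(W)$ and a coset $wW_{X(\pi)}$. These form the set $\park(W)$. The
group $W$ acts by left multiplication, and
\[
\rho[w,\pi]=[wu^{-1},\rho\pi]
\]
with $u$ as in \eqref{eq:rho}. We put $X(p)=wX(\pi)$, and we order $\park(W)$ by
$[w,\pi]\le[w,\pi']$ for $\pi\le\pi'$. Thus, for each $\pi'\ge\pi$, exactly one
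element above $[w,\pi]$ lies over $\pi'$. There is a maximum element $\hat1$,
and $X(\hat1)=0$.

\subsection{The operator $U$}

Let $f=(f_1,\dots,f_n):V\to\C^n$ be the quotient map given by basic invariants
with $\deg f_i=d_i$, and let $\mathbf e=(0,\dots,0,1)$. The \emph{discriminant}
$\Delta$ is, up to a scalar, $\prod_H\alpha_H^{|W_H|}$, where $\alpha_H$ is a
linear form defining the hyperplane $H$. We regard it as a function on $\C^n$.
We use the following facts from \cite[Chapter 6]{OT} and
\cite[Theorem 2.4]{Bes}. The equivariant polynomial vector fields on $V$ have a
$\C[V]^W$-basis $\xi_1,\dots,\xi_n$ with $\xi_j$ homogeneous of degree
$h-d_j+1$. These fields descend to fields on $\C^n$ tangent to $\{\Delta=0\}$.
The matrix $\M=(\xi_jf_i)_{i,j}$ has determinant $\Delta$ up to a scalar, and
$\Delta$ is monic of degree $n$ in $f_n$ up to a scalar. In particular $\Delta$
has degree $nh$ on $V$.

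The entries of $\M$ have degree less than $2h$, so $\M=f_n\M_1+\M_0$ with $\M_0$
and $\M_1$ independent of $f_n$. Moreover $\det\M_1$ is a nonzero constant.
After changing the basis by $\M_1^{-1}$, which preserves homogeneity, we may
assume that $\M_1=I$ and $\Delta=\det\M$. Then
\begin{equation}\label{eq:shift}
\M(z-t\mathbf e)=\M(z)-tI .
\end{equation}
The field $\xi_n$ is linear and equivariant, hence a scalar, and $\M_1=I$ forces
$\xi_n(v)=v/h$.

Let $J(v):V\to\C^n$ be the differential of $f$ at $v$, and let $Q(v):\C^n\to V$
have columns $\xi_1(v),\dots,\xi_n(v)$. Then $JQ=\M$. We define
\begin{equation}\label{eq:U}
U(v)=Q(v)J(v)=\sum_{j=1}^n\xi_j(v)\otimes(df_j)_v .
\end{equation}
For $w\in W$ and $\lambda\in\C$ we have
\begin{equation}\label{eq:equiv}
U(\lambda wv)=\lambda^h\,wU(v)w^{-1}.
\end{equation}
If $z=f(v)$, then $\det(U(v)-t)=\det(\M(z)-t)=\Delta(z-t\mathbf e)$. We write
$\Lambda(v)$ or $\Lambda(z)$ for the multiset of roots of this polynomial.

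\subsection{Monodromy labels}

Choose $v_\infty\in V$ with $f(v_\infty)=-\mathbf e$. It lies on no hyperplane,
and we may choose it so that $cv_\infty=e^{2\pi\ii/h}v_\infty$. Let $z\in\C^n$.
For large $r$ and $\theta\in\mathbb R$ there is a unique continuous
$\sigma_z(r,\theta)\in V$ with
\[
f(\sigma_z(r,\theta))=z-re^{\ii\theta}\mathbf e,\qquad
\lim_{r\to\infty}r^{-1/h}e^{-\ii\theta/h}\sigma_z(r,\theta)=v_\infty .
\]
It depends continuously on $z$.

Call a set $A=\{r_je^{\ii\theta_j}:1\le j\le m\}$ \emph{radial} if all $r_j>0$
and $0>\theta_1>\cdots>\theta_m>-2\pi$. Suppose that
$\Lambda(z)\subseteq A\cup\{0\}$. We continue $\sigma_z$ inwards along each ray.
On a ray missing $A$ it extends continuously to $r=0$, and we put
$v_z=\sigma_z(0,0)\in f^{-1}(z)$. If the ray with angle $\theta$ meets $A$, then
continuing $\sigma_z$ from just outside that point once counterclockwise around
it multiplies $\sigma_z$ by an element $w_z(\theta)\in W$. Put
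$w_j=w_z(\theta_j)$. Define $w_0$ in the same way by continuing $\sigma_z(r,0)$,
for small $r$, around the origin. We call $w_0,\dots,w_m$ the \emph{labels} of
$z$.

\begin{thm}[Bessis {\cite[\S\S5--7, Theorem 7.20]{Bes}}; see also \cite{Dou1}]
\label{thm:bessis}\leavevmode
\begin{enumerate}
\item The map $\Lambda$ from $\C^n$ to the space of $n$-element multisets in
$\C$ is finite.
\item The multiplicity of $0$ in $\Lambda(v)$ is $\codim X(v)$.
\item For radial $A$, the labels give a bijection from
$\{z:\Lambda(z)\subseteq A\cup\{0\}\}$ to the set of reduced factorizations
$c=w_0w_1\cdots w_m$. Moreover $V^{w_0}=X(v_z)$.
\end{enumerate}
\end{thm}

Bessis uses centred multisets and one particular system of paths. Translation in
the direction $\mathbf e$ removes the centring. A change of paths changes the
labels by Hurwitz moves, which permute the reduced factorizations.

We need three rules. The first two follow from the uniqueness of $\sigma_z$:
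\begin{align}
\sigma_z(r,\theta+2\pi)&=c\,\sigma_z(r,\theta),&
w_z(\theta+2\pi)&=c\,w_z(\theta)\,c^{-1},\label{eq:R1}\\
\sigma_{z'}(r,\theta+h\varphi)&=e^{\ii\varphi}\sigma_z(r,\theta),&
w_{z'}(\theta+h\varphi)&=w_z(\theta),\label{eq:R2}
\end{align}
where $z=f(v)$ and $z'=f(e^{\ii\varphi}v)$. For the third, note that
$\sigma_z(0,\theta)$ is constant as long as the ray misses $A$. When the ray
crosses a point of $A$, the definition of $w_z$ gives
\begin{equation}\label{eq:R3}
\sigma_z(0,\theta^+)=w_z(\theta)\,\sigma_z(0,\theta^-),
\end{equation}
where $\theta^+$ and $\theta^-$ are slightly larger and smaller than $\theta$.

\section{A family of vector fields}\label{sec:fields}

Fix $v_0\in V$. For a function $g$ holomorphic near $\Lambda(v_0)$, define a
holomorphic vector field near $v_0$ by
\[
Z_g(v)=\tfrac1h\,g(U(v))\,v .
\]
If $g$ is a polynomial in $t^k$, then $Z_g$ is defined on all of $V$, and it is
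$W\times\Z_{kh}$-equivariant by \eqref{eq:equiv}.

\begin{lem}\label{lem:coord}
On the dense open set where $\Lambda(v)$ consists of distinct nonzero numbers
$t_1,\dots,t_n$, these numbers are local coordinates, and
\[
Z_g=\sum_{i=1}^n t_i\,g(t_i)\frac{\partial}{\partial t_i}.
\]
\end{lem}
\begin{proof}
The set is dense by Theorem~\ref{thm:bessis}(1), and $f$ is a local isomorphism
on it. So we may work in $\C^n$. We have $t_i(z-t\mathbf e)=t_i(z)-t$. Hence
$dt_i(\mathbf e)=1$, and $dt_i$ is invariant under translation by multiples of
$\mathbf e$. Near $z-t_i(z)\mathbf e$ the hypersurface $\{\Delta=0\}$ is given by
$t_i=0$, and the columns of $\M$ are tangent to it. By \eqref{eq:shift} this
says that
\[
dt_i\circ(\M(z)-t_i(z)I)=0 .
\]
So the $dt_i$ are left eigenvectors of $\M$ with distinct eigenvalues, and are
independent. Since $v/h=Q\mathbf e$, we have
$JZ_g=Jg(QJ)Q\mathbf e=\M g(\M)\mathbf e$. Applying $dt_i$ gives $t_ig(t_i)$.
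\end{proof}

Take small disjoint discs around the distinct points $a$ of $\Lambda(v_0)$, and
let $n_a$ be the multiplicity of $a$. The $n$ functions
\[
p_{a,j}=\sum_{t_i\text{ near }a}(t_i-a)^j\qquad(1\le j\le n_a)
\]
are holomorphic near $v_0$. By Theorem~\ref{thm:bessis}(1), $v_0$ is an isolated
common zero of them. By Lemma~\ref{lem:coord}, their Jacobian is not identically
zero.

\begin{lem}\label{lem:zero}
We have $Z_g(v_0)=0$ if and only if $tg(t)$ vanishes on $\Lambda(v_0)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:coord} and continuity,
\[
Z_gp_{a,j}=j\sum_{t_i\text{ near }a}t_ig(t_i)(t_i-a)^{j-1}.
\]
For $j=1$ the value at $v_0$ is $n_a\,a\,g(a)$, which proves one direction.
Conversely, suppose that $ag(a)=0$ for all $a$. Then the right side is a
symmetric holomorphic function of the $t_i$ near $a$ which vanishes when they
all equal $a$. So it lies in the ideal generated by the $p_{a,j}$. The
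derivation $Z_g$ thus preserves this ideal, and hence its radical. The radical
is the maximal ideal of $v_0$, so $Z_g(v_0)=0$.
\end{proof}

Define three vector fields near $v_0$ by taking $g$ as follows.
\[
\begin{array}{c|ccc}
 &D_0&D_1&P\\\hline
\text{near }0&1&0&t^k\\
\text{near }a\ne0&0&(t-a)/t&0
\end{array}
\]
They vanish at $v_0$ by Lemma~\ref{lem:zero}. By Lemma~\ref{lem:coord},
\begin{equation}\label{eq:brackets}
[D_0,D_1]=[D_1,P]=0,\qquad[D_0,P]=kP .
\end{equation}
Also $p_{a,j}$ is a joint eigenfunction of $(D_0,D_1)$, with eigenvalue $(j,0)$
if $a=0$ and $(0,j)$ otherwise.

\begin{lem}\label{lem:linear}
Let $X=X(v_0)$. The linear part of $D_0$ at $v_0$ is zero on $X$ and is
multiplication by $1/\eta$ on $V_\eta(X)$.
\end{lem}
\begin{proof}
Let $v\in X$ be near $v_0$. Then $X(v)=X$, so by Theorem~\ref{thm:bessis}(2) all
points of $\Lambda(v)$ near $0$ are equal to $0$. Hence $D_0(v)=0$ by
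Lemma~\ref{lem:zero}. This proves the first claim.

Write $V=X\oplus V_1\oplus\cdots\oplus V_s$ according to the irreducible
components $W_j$ of $W_X$. Let $W_j$ have rank $r_j$, Coxeter number $h_j$ and
discriminant $\Delta_j$. The linear part of $D_0$ commutes with $W_X$, so it is
a scalar $\lambda_j$ on $V_j$.

Near $z_0=f(v_0)$, the space $V/W$ is isomorphic to $X\times\prod_jV_j/W_j$, and
$\Delta$ is a unit times $\prod_j\Delta_j$. On $V_j/W_j$, the function
$\Delta_j$ is the determinant of an $r_j\times r_j$ matrix whose entries vanish
at the origin. Hence $\Delta_j(z_0-t\mathbf e)$ vanishes to order at least $r_j$
at $t=0$. The product over $j$ vanishes to order exactly $\sum r_j$ by
Theorem~\ref{thm:bessis}(2). So the order is exactly $r_j$ for each $j$.

By the Weierstrass preparation theorem, $\Delta_j$ is therefore a unit times a
holomorphic function $\delta_j$ which is the product of $r_j$ of the $t_i$ near
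$0$. Lemma~\ref{lem:coord} gives $D_0\delta_j=r_j\delta_j$. Thus
$D_0\Delta_j=(r_j+\epsilon)\Delta_j$ for a holomorphic function $\epsilon$
vanishing at $v_0$. On the other hand, $\Delta_j$ is a homogeneous polynomial of
degree $r_jh_j$ on $V_j$. Comparing terms of lowest order at $v_0$ gives
$\lambda_jr_jh_j=r_j$.
\end{proof}

Now let $\Gamma\le W\times\Z_{kh}$ be a subgroup fixing $v_0$, and let
$L=V^\Gamma$. By \eqref{eq:equiv}, an element of $\Gamma$ multiplies $\Lambda$
by a $k$th root of unity, and this preserves $\Lambda(v_0)$ and the three
functions in the table. So $D_0$, $D_1$ and $P$ are $\Gamma$-equivariant, and
hence tangent to $L$.

\begin{lem}\label{lem:formal}
There are formal coordinates $x_i,y_j$ on $L$ at $v_0$ in which
\[
D_0=\sum_i\lambda_ix_i\frac{\partial}{\partial x_i},\qquad
D_1=\sum_j\mu_jy_j\frac{\partial}{\partial y_j},
\]
with all $\lambda_i,\mu_j>0$. The $\lambda_i$ are the numbers $1/\eta$, each
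repeated $\dim(L\cap V_\eta(X(v_0)))$ times.
\end{lem}
\begin{proof}
Let $\mathcal O$ be the completed local ring of $V$ at $v_0$, with maximal ideal
$\mathfrak m$. The Jordan decompositions of $D_0$ on the algebras
$\mathcal O/\mathfrak m^N$ are compatible, and their nilpotent parts define a
derivation of $\mathcal O$. This derivation kills every eigenfunction of $D_0$,
in particular all $p_{a,j}$. Their Jacobian is nonzero, so the derivation is
zero. The same holds for $D_1$. Hence $D_0$ and $D_1$ are commuting semisimple
operators on each $\mathcal O/\mathfrak m^N$, and also on the corresponding
quotients for $L$. We can therefore choose formal coordinates on $L$ which are
joint eigenfunctions.

Let $x$ be one of them. Some $p_{a,j}$ is not identically zero on the $x$-axis,
so it contains a monomial $x^e$ with $e\ge1$. Hence $e$ times the eigenvalue of
$x$ is $(j,0)$ or $(0,j)$. This gives the stated form, and
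Lemma~\ref{lem:linear} identifies the $\lambda_i$.
\end{proof}

The \emph{multiplicity} of an isolated zero of a vector field is the dimension
of the local ring modulo the components of the field.

\begin{prop}\label{prop:mult}
Let $g$ be a polynomial in $t^k$ which has a simple zero at each nonzero point
of $\Lambda(v_0)$. Then $v_0$ is an isolated zero of $Z_g|_L$. Its multiplicity
is $1$ if $g(0)\ne0$, and is
\[
\prod_\eta(k\eta+1)^{\dim(L\cap V_\eta(X(v_0)))}
\]
if $g$ vanishes to order exactly $k$ at $0$.
\end{prop}
\begin{proof}
Multiplying $g$ by a function without zeros near $\Lambda(v_0)$ multiplies $Z_g$
by an invertible holomorphic matrix. This does not change the ideal of its
components. So we may replace $Z_g$ by $D_0+D_1$ in the first case, and by
$P+D_1$ in the second. The first case now follows from Lemma~\ref{lem:formal}.

In the second case the zero is isolated by Lemma~\ref{lem:zero} and
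Theorem~\ref{thm:bessis}(1). Applying the spectral projections of $U$ to
$P+D_1$, we see that the ideal is generated by the components of $P$ and of
$D_1$. On $L$, the components of $D_1$ generate the ideal $(y_j)_j$. By
\eqref{eq:brackets}, $Py_j$ has eigenvalue $(k,\mu_j)$, so it lies in that
ideal. Likewise $Px_i$ has eigenvalue $(k+\lambda_i,0)$. So $Px_i$ is a
polynomial in the $x$'s alone, homogeneous of degree $k+\lambda_i$ when $x_i$
has weight $\lambda_i$. By the weighted B\'ezout theorem the multiplicity is
$\prod_i(k+\lambda_i)/\lambda_i$, as claimed.
\end{proof}

\section{Interpretation of noncrossing parking functions}\label{sec:park}

Let $\theta_j=-(2j-1)\pi/k$. The roots of $t^k+1$ form the radial set
$A=\{e^{\ii\theta_j}:1\le j\le k\}$. For $\pi\in\nck(W)$, let $z_\pi$ be the
point with labels $\pi$ given by Theorem~\ref{thm:bessis}(3). We define
\[
v([w,\pi])=w\,v_{z_\pi}.
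\]
This is well defined, because the stabilizer of $v_{z_\pi}$ is $W_{X(\pi)}$.
Note that $X(v(p))=X(p)$. Put $\omega=e^{-2\pi\ii/kh}$.

\begin{prop}\label{prop:bij}
The map $p\mapsto v(p)$ is a $W\times\Z_{kh}$-equivariant bijection from
$\park(W)$ to the set of solutions of $U(v)^kv+v=0$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:zero}, the solutions are the $v$ with
$\Lambda(v)\subseteq A\cup\{0\}$. By Theorem~\ref{thm:bessis}(3) they form one
orbit $Wv_{z_\pi}\cong W/W_{X(\pi)}$ for each $\pi$. So the map is a
$W$-equivariant bijection.

Let $z=z_\pi$ and $z'=f(\omega v_z)$. By \eqref{eq:R2} we have
$w_{z'}(\theta-2\pi/k)=w_z(\theta)$. So the label of $z'$ at $\theta_{j+1}$ is
$w_j$ for $1\le j<k$. By \eqref{eq:R1}, its label at $\theta_1$ is
\[
w_z(\pi/k)=w_z(\theta_k+2\pi)=cw_kc^{-1}=u .
\]
The label at the origin is determined by the others, so $z'=z_{\rho\pi}$. By
\eqref{eq:R2} and \eqref{eq:R3},
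\[
v_{z'}=\omega\,\sigma_z(0,2\pi/k)=\omega\,u\,v_z .
\]
Therefore $\omega\,v([w,\pi])=wu^{-1}v_{z'}=v(\rho[w,\pi])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:park}]
The map $\Theta$ is equivariant and homogeneous of degree $kh+1$ by
\eqref{eq:equiv}. If $\Theta(v)=0$, then $\Lambda(v)$ contains only $0$ by
Lemma~\ref{lem:zero}, so $v=0$ by Theorem~\ref{thm:bessis}(2). Thus $\Theta$ is
admissible. Its fixed points are simple by Proposition~\ref{prop:mult} with
$g=t^k+1$ and $\Gamma=1$. They form a copy of $\park(W)$ by
Proposition~\ref{prop:bij}.

Let $\Theta'$ be any admissible map with simple fixed points, and let
$\Gamma\le W\times\Z_{kh}$. Then $\Theta'$ restricts to a map of $V^\Gamma$
which vanishes only at the origin and has simple fixed points. By B\'ezout's
theorem their number is
\begin{equation}\label{eq:marks}
(kh+1)^{\dim V^\Gamma}.
\end{equation}
By Burnside's theorem, a finite set with an action of a finite group is
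determined by the numbers of fixed points of all subgroups. So the fixed point
sets of $\Theta$ and $\Theta'$ are isomorphic.
\end{proof}

\begin{remark}\label{rem:strong}
The strong version of the conjecture in \cite{ARR} asserts that the fixed points
are simple for every admissible map. This is false. For $W=B_3$ and $k=1$, let
\[
\Theta_i(x)=x_i\Bigl(x_1^6+x_2^6+x_3^6+x_i^2\sum_{j\ne i}x_j^4\Bigr).
\]
Put $y_i=x_i^2$. The first two brackets differ by $(y_1-y_2)(y_3^2-y_1y_2)$, and
similarly for the other pairs. So at a zero of $\Theta$, either all nonzero
$y_i$ are equal, or the $y_i$ are proportional to the three cube roots of unity.
The bracket belonging to a nonzero $y_i$ is then $y_i^3$ times $1$, $3$, $5$ or
$2$. Hence $\Theta$ is admissible. But at the fixed point $(1,0,0)$ the Jacobian
matrix of $\Theta(x)-x$ is $\operatorname{diag}(6,0,0)$. In particular, the
simplicity of fixed points on one-dimensional flats stated in \cite[\S2]{ARR}
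holds only in the direction of the flat.
\end{remark}

We next count the invariant elements below a given parking function. To do so we
add a second circle of points to $A$ and shrink it to the origin.

\begin{prop}\label{prop:below}
The group $W\times\Z_{kh}$ preserves the order of $\park(W)$. If a subgroup
$\Gamma$ fixes $p'$, then the number of $\Gamma$-fixed elements $p\le p'$ is
\[
\prod_\eta(k\eta+1)^{\dim(V^\Gamma\cap V_\eta(X(p')))}.
\]
\end{prop}
\begin{proof}
Let $g_\varepsilon(t)=(t^k+\ii\varepsilon^k)(t^k+1)$. For $0<\varepsilon<1$ its
roots form a radial set, in which the inner point
$\varepsilon e^{\ii(\theta_j+\pi/2k)}$ immediately precedes the outer point
$e^{\ii\theta_j}$. For $\pi\le\pi'$, let $z_\varepsilon$ be the point whose
labels are the factors in \eqref{eq:pair}. Thus $u_j$ is the $j$th inner label
and $w_j'$ is the $j$th outer label. For $p=[w,\pi]$ and $p'=[w,\pi']$, put
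\[
v_\varepsilon(p,p')=w\,v_{z_\varepsilon}.
\]
As in Proposition~\ref{prop:bij}, this is a $W$-equivariant bijection from the
pairs $p\le p'$ to the zeros of $Z_{g_\varepsilon}$. Multiplication by $\omega$
shifts the labels by two places. The two rays crossed in \eqref{eq:R3}
contribute $(cu_kc^{-1})(cw_k'c^{-1})=cw_kc^{-1}$. Hence
\begin{equation}\label{eq:pairrot}
\omega\,v_\varepsilon(p,p')=v_\varepsilon(\rho p,p''),
\end{equation}
where $p''$ is the element above $\rho p$ which lies over $\rho\pi'$.

We claim that $v_\varepsilon(p,p')\to v(p')$ as $\varepsilon\to0$. The points
$z_\varepsilon$ are bounded by Theorem~\ref{thm:bessis}(1). Any limit point $z$
has $\Lambda(z)\subseteq A\cup\{0\}$. The outer labels are computed along fixed
paths which stay away from the inner points, so $z$ has the same outer labels
$w_j'$. Hence $z=z_{\pi'}$ by Theorem~\ref{thm:bessis}(3), and
$z_\varepsilon\to z$. It follows that
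$\sigma_{z_\varepsilon}(r,0)\to\sigma_z(r,0)$ for each $r>0$.

Choose a neighbourhood of $z$ whose preimage is a disjoint union of arbitrarily
small neighbourhoods of the points of $f^{-1}(z)$. If $r_0$ is small, and then
$\varepsilon$ is small, the path $\sigma_{z_\varepsilon}(r,0)$ for
$0\le r\le r_0$ lies in this preimage. Its point at $r=r_0$ lies in the
neighbourhood of $v_z$, so the whole path does. Thus
$v_{z_\varepsilon}\to v_z$, which proves the claim.

Letting $\varepsilon\to0$ in \eqref{eq:pairrot} gives $p''=\rho p'$. So $\rho$
preserves the order, and $v_\varepsilon$ is $W\times\Z_{kh}$-equivariant.

Consequently, for small $\varepsilon$, the $\Gamma$-fixed elements $p\le p'$
correspond to the zeros of $Z_{g_\varepsilon}|_{V^\Gamma}$ near $v(p')$. These
zeros are simple by Proposition~\ref{prop:mult}. Their number is therefore the
multiplicity of $v(p')$ as a zero of $Z_{g_0}|_{V^\Gamma}$. Since
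$g_0=t^k(t^k+1)$, the same proposition gives the result.
\end{proof}

\section{Chain enumeration}\label{sec:chains}

Fix $d\mid kh$, and write $E=\ker(w_E-\zeta)$ with $w_E\in W$. Besides the facts
quoted in the introduction, we use two more from \cite{LS} and
\cite[Chapter 11]{LT}. Every $\zeta$-eigenvector of an element of $W$ has a
conjugate in $E$. The $f_i$ with $d\mid d_i$ restrict to basic invariants of
$W(d)$, so two points of $E$ which are conjugate under $W$ are conjugate under
$W(d)$.

The element $\gamma=(w_E,\rho^{kh/d})$ acts on $V$ as $\zeta^{-1}w_E$, with
fixed space $E$. Let $\mathcal P$ be the set of parking functions fixed by
$\gamma$, that is, those with $v(p)\in E$. The group $W(d)$ acts on
$\mathcal P$. For $p\in\mathcal P$, let $Y(p)=E\cap X(p)$. This is the smallest
flat of $W(d)$ containing $v(p)$, and $W_{Y(p)}=W_{X(p)}$.

\begin{lem}\label{lem:lift}
The projection $[w,\pi]\mapsto\pi$ induces a bijection from the $W(d)$-orbits of
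multichains $p_1\le\cdots\le p_\ell$ in $\mathcal P$ to the multichains
$\pi_1\le\cdots\le\pi_\ell$ in $\nck(W)_d$. The stabilizer of
$p_1\le\cdots\le p_\ell$ in $W(d)$ is $C(Y(p_1))$.
\end{lem}
\begin{proof}
Multichains in $\mathcal P$ project into $\nck(W)_d$. Conversely, take a
multichain in $\nck(W)_d$. The orbit $Wv_{z_{\pi_1}}$ is stable under $\zeta$,
so it meets $E$, and it does so in a single $W(d)$-orbit. Choose
$p_1\in\mathcal P$ over $\pi_1$, and let $p_i$ be the element above $p_1$ which
lies over $\pi_i$. Then $\gamma p_i$ is also above $p_1$ and lies over $\pi_i$.
Hence $p_i\in\mathcal P$. The lift is determined by $p_1$, which proves the
bijection. For the same reason its stabilizer is that of $v(p_1)$, and this is
$C(Y(p_1))$ by Steinberg's theorem.
\end{proof}

\begin{defn}\label{def:type}
The \emph{type} of a multichain in $\nck(W)_d$ is the $W(d)$-orbit of the flag
$Y(p_1)\supseteq\cdots\supseteq Y(p_\ell)$, where $p_1\le\cdots\le p_\ell$ is
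any lift to $\mathcal P$.
\end{defn}

For a flat $Z$ of $W(d)$, let $\Gamma_Z$ be the group generated by $\gamma$ and
$W_Z$. Its fixed space is $Z$. So it fixes $p$ if and only if $v(p)\in Z$.

\begin{lem}\label{lem:K}
Let $p'\in\mathcal P$ and $Y\supseteq Y'=Y(p')$. The number of $p\in\mathcal P$
with $p\le p'$ and $Y(p)=Y$ is $K(Y,Y')$.
\end{lem}
\begin{proof}
Write $V_\eta=V_\eta(Y')$. Let $Z\supseteq Y'$ be a flat of $W(d)$. By
Proposition~\ref{prop:below} applied to $\Gamma_Z$, the number of $p\le p'$ in
$\mathcal P$ with $Y(p)\subseteq Z$ is
$\prod_\eta(k\eta+1)^{\dim(Z\cap V_\eta)}$. Every such $p$ has
$Y(p)\supseteq Y'$. By M\"obius inversion in the lattice of flats of $W(d)$,
ordered by reverse inclusion, the required number is
\[
\sum_{Y\supseteq Z\supseteq Y'}\mu(Y,Z)\prod_\eta(k\eta+1)^{\dim(Z\cap V_\eta)}.
\]
The element $w_E$ preserves $Y'$. So it normalizes $W_{Y'}$ and preserves
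$X(p')$ and each $V_\eta$. Hence $E=Y'\oplus\bigoplus_\eta(E\cap V_\eta)$. Each
hyperplane of $W$ containing $Y'$ contains all but one of the $V_\eta$.
Therefore the interval from $Y$ to $Y'$ is the product of the intersection
lattices defining the $\chi_\eta(Y,Y';t)$, and the sum factors as $K(Y,Y')$.
\end{proof}

\begin{lem}\label{lem:long}
Let $Y$ be a flat of $W(d)$. The number of multichains $p_1\le\cdots\le p_\ell$
in $\mathcal P$ with $v(p_1)\in Y$ is $(\ell kh+1)^{\dim Y}$. The number with
$Y(p_1)=Y$ is $\chi(Y;\ell kh+1)$.
\end{lem}
\begin{proof}
We use Armstrong's bijection \cite{Arm} between multichains in $\nck(W)$ and
elements of $\operatorname{NC}^{(k\ell)}(W)$. For $j\ge1$, write the $j$th
factor of $\pi_i$ as $u_{j,i}u_{j,i+1}\cdots u_{j,\ell}$. The multichain
corresponds to
\[
\tilde\pi=(w_0;u_{1,1},\dots,u_{1,\ell},\dots,u_{k,1},\dots,u_{k,\ell}),
\]
where $w_0$ is the first factor of $\pi_1$. Sending $([w,\pi_i])_i$ to
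$[w,\tilde\pi]$ gives a $W$-equivariant bijection from the multichains in
$\park(W)$ to $\operatorname{Park}^{(k\ell)}(W)$. By \eqref{eq:rho}, it carries
$\rho$ to the $\ell$th power of the rotation of
$\operatorname{Park}^{(k\ell)}(W)$. That power also acts on $V$ by $\omega$.
Hence the first claim is \eqref{eq:marks} for the parameter $k\ell$ and the
group $\Gamma_Y$. The second follows by M\"obius inversion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $p_\ell,p_{\ell-1},\dots,p_1$ in turn, starting below $\hat1$. By
Lemma~\ref{lem:K}, there are $\prod_iK(Y_i,Y_{i+1})$ multichains in $\mathcal P$
with $Y(p_i)=Y_i$ for all $i$. By Lemma~\ref{lem:lift}, we must count the orbits
of $N(Y_1,\dots,Y_\ell)$ on them, and each has stabilizer $C(Y_1)$. This gives
the first formula. The second follows in the same way from
Lemma~\ref{lem:long}.
\end{proof}

\begin{example}
Let $W=S_4$ and $d=2$. Then $E=\{(x,y,-x,-y)\}$ and $W(2)=B_2$. Take $Y_1=E$ and
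$Y_2=\{x=y\}$. Here $W_{Y_2}=S_2\times S_2$, and $E\cap V_2(Y_2)$ is a line. So
$K(Y_1,Y_2)=2k$ and $K(Y_2,0)=4k$. The flag has a stabilizer of order $4$, and
there are $2k^2$ chains of this type.
\end{example}

We also obtain a uniform proof of the following extension of Armstrong's
conjecture. It was previously available through the case-by-case theorem in
\cite{KM2}.

\begin{cor}\label{cor:zeta}
The number of multichains $\pi_1\le\cdots\le\pi_\ell$ in $\nck(W)_d$ is
\[
\prod_{i:\;d\mid d_i}\frac{\ell kh+d_i}{d_i}.
\]
\end{cor}
\begin{proof}
By Lemma~\ref{lem:long}, an element $w\in W(d)$ fixes $(\ell kh+1)^{\dim E^w}$
multichains in $\mathcal P$. By Lemma~\ref{lem:lift} we must average this over
$W(d)$. Now apply the Shephard--Todd identity
$\sum_wt^{\dim E^w}=\prod_{d\mid d_i}(t+d_i-1)$.
\end{proof}

\section{Rank selection}\label{sec:rank}

Let $T(Y;s_2,\dots,s_{\ell+1})$ be the number of multichains in $\mathcal P$
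with $Y(p_1)=Y$ and with the indicated rank jumps. The corresponding number in
$\nck(W)_d$ is obtained by dividing by $[N(Y):C(Y)]$. Let $r=\dim Y$. By
Lemma~\ref{lem:K}, we have $T(Y;r)=\chi(Y;kh+1)$ and
\begin{equation}\label{eq:rec}
T(Y;s,s_3,\dots,s_{\ell+1})=
\sum_{\substack{Z\subseteq Y\\ \dim Z=r-s}}K(Y,Z)\,T(Z;s_3,\dots,s_{\ell+1}).
\end{equation}
We put
\[
\kappa_s=\sum_{Z\subseteq Y,\ \dim Z=r-s}K(Y,Z).
\]
Lemmas~\ref{lem:K} and \ref{lem:long} also give
\begin{equation}\label{eq:conv}
\sum_{Z\subseteq Y}K(Y,Z)\,\chi(Z;x+1)=\chi(Y;x+kh+1)
\end{equation}
for $x=kh,2kh,\dots$. Hence \eqref{eq:conv} is an identity of polynomials in
$x$.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
By assumption, $\chi(Z;x+1)=a^jj!\binom{x/a}{j}$ whenever $Z\subseteq Y$ has
dimension $j$. Expand the right side of \eqref{eq:conv} by Vandermonde's
identity, and compare the coefficients of $\binom{x/a}{r-s}$. This gives
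\begin{equation}\label{eq:kappa}
\kappa_s\,a^{r-s}(r-s)!=a^rr!\binom{kh/a}{s}.
\end{equation}
Every flat contained in $Y$ has step $a$. So \eqref{eq:rec} and induction on
$\ell$ yield $T(Y;s_2,\dots,s_{\ell+1})=a^rr!\prod_{i\ge2}\binom{kh/a}{s_i}$.
\end{proof}

We now specialize to the infinite families. For $W=S_n$ and $d=1$, every flat
has step $1$. A flat with $b_i$ blocks of size $i$ has dimension $b-1$, where
$b=\sum b_i$, and $[N(Y):C(Y)]=\prod b_i!$. This gives \cite[Theorem 1.1]{Kim}.

Otherwise let $W$ be $S_n$ (with $m=1$), $G(m,1,n)$ or $G(m,m,n)$, and let
$a=\operatorname{lcm}(d,m)$. A $\zeta$-eigenspace of a monomial matrix has a
basis of vectors with disjoint supports. Along each support the entries are
successive powers of $\zeta$, up to $m$th roots of unity. So the arrangement
induced on $E$ is that of $G(a,1,\dim E)$, unless $W=G(m,m,n)$ and $E=V$. All
flats of this arrangement have step $a$. For $S_n$ with $d\ge2$, and for
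$G(m,1,n)$, we have $W(d)=G(a,1,\dim E)$. A flat with $b_i$ nonzero blocks of
size $i$ then has $[N(Y):C(Y)]=a^b\prod b_i!$, and Theorem~\ref{thm:rank}
becomes
\[
\binom{b}{b_1,b_2,\dots}\binom{kh/a}{s_2}\cdots\binom{kh/a}{s_{\ell+1}}.
\]
This contains both \cite[Theorem 1.2]{Kim} and \eqref{eq:kim}.

In the remaining case, $W=G(m,m,n)$ and $E=V$, the rotation acts trivially on
$\nck(W)$. A flat is described by a set of coordinates which vanish on it,
called the \emph{zero block}, together with a partition of the other coordinates
into blocks. The coordinates in a block agree up to prescribed $m$th roots of
unity. The zero block is empty or has at least two elements. Put
\[
N=k(n-1),\qquad B=\prod_{j=2}^{\ell+1}\binom{N}{s_j},
\]
and let $B_i$ be obtained from $B$ by replacing $s_i$ by $s_i-1$. For $m=2$ the
next result is \cite[Theorem 1.3]{Kim}.

\begin{thm}\label{thm:D}
Let $m\ge2$ and $n\ge3$. Let $b=\sum b_i=s_2+\cdots+s_{\ell+1}$ and $s_1=n-b$.
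Consider the multichains in $\nck(G(m,m,n))$ with rank jump vector
$(s_1,\dots,s_{\ell+1})$ such that $X(\pi_1)$ has $b_i$ nonzero blocks of size
$i$. Their number is $\binom{b}{b_1,\dots,b_n}B$ if $\sum ib_i\le n-2$, and
\[
m\binom{b}{b_1,\dots,b_n}B+
\frac1{b-1}\binom{b-1}{b_1-1,b_2,\dots,b_n}\sum_{i=2}^{\ell+1}(s_i-1)B_i
\]
if $\sum ib_i=n$. The second term is omitted when $b_1=0$.
\end{thm}
\begin{proof}
Let $\beta(Y)$ be the number of singleton blocks of $Y$ if its zero block is
empty, and let $\beta(Y)=0$ otherwise. Write $r=\dim Y$ and $\beta=\beta(Y)$.
Note that $\beta>0$ implies $r\ge2$. The arrangement on $Y$ is that of
$G(m,1,r)$ with $\beta$ coordinate hyperplanes removed. By deletion and
restriction,
\[
\chi(Y;x+1)=m^rr!\binom{x/m}{r}+\beta m^{r-1}(r-1)!\binom{x/m}{r-1}.
\]
We claim that
\begin{equation}\label{eq:TD}
T(Y;s_2,\dots,s_{\ell+1})=m^rr!\,B+\beta m^{r-1}(r-2)!\sum_i(s_i-1)B_i .
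\end{equation}
Since $kh=mN$, this holds for $\ell=1$. If $\beta=0$, then $Y$ has step $m$ and
the claim has already been proved. So assume that $\beta>0$.

Let $\kappa_s'$ be the sum of $K(Y,Z)\beta(Z)$ over the $Z\subseteq Y$ of
dimension $r-s$. To choose such a $Z$ with empty zero block and a marked
singleton, we first choose a singleton of $Y$. We then merge the other $r-1$
blocks into $r-1-s$ blocks, with $m^s$ choices of roots of unity. The group
$W_Z$ is a product of symmetric groups, and $K(Y,Z)$ is the same as for the
corresponding flats of $S_{n-1}$. So \eqref{eq:kappa} for $S_{n-1}$ gives
\[
\kappa_s'=\beta m^s\frac{(r-2)!}{(r-2-s)!}\binom Ns\quad(0\le s\le r-2),
\]
and $\kappa_s'=0$ for other $s$. Comparing the coefficients of
$\binom{x/m}{r-s}$ in \eqref{eq:conv}, we get
\[
m^{r-s}(r-s)!\,(\kappa_s+\kappa_{s-1}')
=m^rr!\binom Ns+\beta m^{r-1}(r-1)!\binom N{s-1}.
\]
Hence
\[
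m^{r-s}(r-s)!\,\kappa_s=m^rr!\binom Ns+\beta m^{r-1}(r-2)!\,(s-1)\binom N{s-1}.
\]
Now substitute \eqref{eq:TD} for shorter multichains into \eqref{eq:rec}, with
$s=s_2$. The terms with $\kappa_s$ give $m^rr!B$ and the summand $i=2$ of
\eqref{eq:TD}. The terms with $\kappa_s'$ give the summands $i\ge3$. When
$r-s\le1$ these summands vanish, as does $\kappa_s'$. This proves
\eqref{eq:TD}.

Finally, we must add $T\cdot|W_Y|/|W|$ over all flats $Y$ with the given block
sizes. If the zero block has size $n_0$, there are
$m^{n-n_0-b}\,n!/(n_0!\prod_i i!^{b_i}b_i!)$ such flats. We have
$|W|=m^{n-1}n!$. Also $|W_Y|=\prod_i i!^{b_i}$ if $n_0=0$, with an extra factor
$m^{n_0-1}n_0!$ if $n_0\ge2$. So $T$ is multiplied by $m^{1-b}/\prod b_i!$ in
the first case and by $m^{-b}/\prod b_i!$ in the second. The theorem follows.
\end{proof}

\begin{example}
Let $W=E_8$ and $d=3$. Then $W(3)=G_{32}$, with degrees $12,18,24,30$, and all
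its flats have step $6$ by \cite{OS}. By Theorem~\ref{thm:rank}, the number of
multichains with rank jump vector $(s_1,\dots,s_{\ell+1})$ is
$C_{s_1}\prod_{i\ge2}\binom{5k}{s_i}$ for some constants $C_s$.
Corollary~\ref{cor:zeta} gives
$\sum_sC_s\binom{5k\ell}{4-s}=\frac15\binom{5k\ell+5}{4}$. So the number is
\[
\frac15\binom5{s_1}\binom{5k}{s_2}\cdots\binom{5k}{s_{\ell+1}}.
\]
\end{example}

\section{The conjecture of Reiner and Sommers}\label{sec:RS}

Let $W$ be the Weyl group of a complex simple adjoint group $G$, and identify
$V$ with a Cartan subalgebra. For a nilpotent element $\nu$, let $\B_\nu$ be the
variety of Borel subalgebras containing $\nu$. Let $A(\nu)$ be the component
group of its centralizer $Z_G(\nu)$. The Springer action defines graded
characters $Q_{\nu,\phi}$ of $W$ by
\[
\sum_iq^i\operatorname{tr}\bigl(w\alpha,H^{2i}(\B_\nu)\bigr)
=\sum_{\phi}Q_{\nu,\phi}(w;q)\,\phi(\alpha),
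\]
where $\alpha\in A(\nu)$ and $\phi$ runs over the irreducible characters of
$A(\nu)$. The action on $H^0$ is taken to be trivial. The nonzero $Q_{\nu,\phi}$
are triangular with respect to the irreducible characters of $W$, with powers of
$q$ on the diagonal; see \cite{BM} and \cite[\S2]{RS}. So they remain linearly
independent at every $q\ne0$. Following \cite{RS}, define polynomials
$F_{\nu,\phi}$ by
\begin{equation}\label{eq:F}
\frac{\det(1-q^{kh+1}w)}{\det(1-qw)}
=\sum_{\nu,\phi}F_{\nu,\phi}(q)\,Q_{\nu,\phi}(w;q),
\end{equation}
where $\nu$ runs over representatives of the nilpotent orbits. For a flat $X$,
let $\nu_X$ be a principal nilpotent element of the Levi subalgebra centralizing
$X$. The orbits of $X$ and of $\nu_X$ determine each other, and by definition
$\operatorname{Krew}(X;q)=F_{\nu_X,1}(q)$.

Statements of the following kind, for particular Levi subalgebras, are due to
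Shoji \cite{Sho}. We use the localization method of Goresky and MacPherson
\cite{GM}.

\begin{lem}\label{lem:green}
Let $x\in V$ satisfy $\zeta x\in Wx$, and let $\nu=\nu_{X(x)}$. There is an
$\alpha\in A(\nu)$ such that, for all $w\in W$,
\[
\sum_\phi Q_{\nu,\phi}(w;\zeta)\,\phi(\alpha)=\#\{v\in Wx:wv=\zeta v\}.
\]
\end{lem}
\begin{proof}
Let $X=X(x)$, and let $S$ be the connected centre of the Levi subgroup $Z_G(x)$.
Its Lie algebra is $X$. Choose $y\in G$ with $yx=\zeta x$. Then $y$ normalizes
$Z_G(x)$. The principal nilpotent elements of the Levi subalgebra form one
orbit, so we may multiply $y$ by an element of $Z_G(x)$ to arrange that
$y\nu=\nu$. Let $\alpha$ be the class of $y$.

We use the following standard facts about $H=H_S^*(\B_\nu)$; see \cite[\S7]{GM}
and \cite[\S3.1]{PV}. As $\B_\nu$ has no odd cohomology \cite{DLP}, $H$ is a
graded free $\C[X]$-module with fibre $H^*(\B_\nu)$ at $0$. The Springer action
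lifts to a $\C[X]$-linear action on $H$, which commutes with the normalizer of
$S$ in $Z_G(\nu)$. The restriction map from the equivariant cohomology
$\C[X]\otimes_{\C[V]^W}\C[V]$ of the flag variety is $W$-equivariant, where $W$
acts on the second factor.

By the localization theorem, the fibre of $H$ at $x$ is the cohomology of the
set of Borel subalgebras $\mathfrak b$ containing both $x$ and $\nu$. Send
$\mathfrak b$ to the image of $x$ in
$\mathfrak b/[\mathfrak b,\mathfrak b]\cong V$. Among all Borel subalgebras
containing $x$, the fibres of this map are flag varieties of $Z_G(x)$, indexed
by $Wx$. Each has exactly one point containing $\nu$, because $\nu$ is
principal. So the fibre of $H$ at $x$ is the space of functions on $Wx$. Every
such function is a restriction from $\C[V]$, so $W$ acts on them in the natural
way.

Let $\tau$ act on $H^{2i}_S(\B_\nu)$ as $\zeta^iwy$. It has finite order. Its
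action on $\C[X]$ fixes every point of the line $\C x$, so it acts on the fibres
of $H$ along this line, with constant trace. The trace at $0$ is the left side
of the identity. At $x$, the operator $\tau$ sends a function $\psi$ on $Wx$ to
$v\mapsto\psi(\zeta w^{-1}v)$. Its trace is the right side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RS}]
Let $w\in W$. Since $\zeta^{kh}=1$ and $w$ is real, the left side of
\eqref{eq:F} at $q=\zeta$ is $(kh+1)^{\dim\ker(w-\zeta)}$. By
\eqref{eq:marks}, this is the number of $p\in\park(W)$ with
$wv(p)=\zeta v(p)$. By Proposition~\ref{prop:bij}, each such $p$ lies over an
element $\pi\in\nck(W)_d$. Apply Lemma~\ref{lem:green} to $x=v_{z_\pi}$ for each
$\pi\in\nck(W)_d$, and call the resulting element $\alpha_\pi$. We obtain
\[
\sum_{\nu,\phi}F_{\nu,\phi}(\zeta)\,Q_{\nu,\phi}(w;\zeta)
=\sum_{\pi\in\nck(W)_d}\ \sum_\phi\phi(\alpha_\pi)\,
Q_{\nu_{X(\pi)},\phi}(w;\zeta).
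\]
By linear independence, we may compare the coefficients of $Q_{\nu_X,1}$. On the
left we get $\operatorname{Krew}(X;\zeta)$. On the right we get the number of
$\pi\in\nck(W)_d$ with $X(\pi)$ conjugate to $X$.
\end{proof}

\end{document}
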